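\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb, enumerate, mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\title{Non-vanishing of Dirichlet twists to composite moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all but $O(q^{1-\eta})$ of the primitive twists modulo $q$ of a newform of even weight have non-zero central value, provided that the two largest invariant factors of $(\ZZ/q\ZZ)^\times$ have ratio at least $q^{\delta}$. This includes every $q$ whose unit group has exponent at least $q^{1/2+\delta}$, and it gives a power saving for ranks of elliptic curves over the corresponding cyclotomic fields. The main tool is an estimate for Kloosterman transforms on subgroups whose index is an arbitrarily small power of $q$.
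\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The growth of the rank of an elliptic curve in cyclotomic fields is controlled by the central values of the Dirichlet twists of its $L$-function. D.~Rohrlich \cite{Ro} showed that only finitely many of these values vanish if the primes dividing the modulus are kept in a finite set. G.~Chinta \cite{Ch} showed that almost none of them vanish if the modulus is a large prime. We are concerned with the same question for a general modulus.

Write $e(z)=e^{2\pi i z}$ and let
\[
f(z)=\sum_{n\ge 1}A(n)n^{\frac{k-1}{2}}e(nz)
\]
be a normalized newform of weight $k\ge 2$ for $\Gamma_1(N)$. For a Dirichlet character $\chi$ put $L(s,f,\chi)=\sum_{n\ge1}A(n)\chi(n)n^{-s}$, and set
\[
\cZ(q)=\{\chi \bmod q \text{ primitive} : L(\tfrac12,f,\chi)=0\}.
\]

\begin{prob}\label{Prob}
Let $k$ be even. Show that $|\cZ(q)|=o(\varphi(q))$ as $q\to\infty$, if possible with a power saving.
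\end{prob}

The known results deal with one Galois orbit of characters at a time, and they need that orbit to be large. For prime $q$, Chinta proved non-vanishing for all characters of order at least $q^{7/8+\epsilon}$. The exponent was lowered to $45/52$ in \cite{DK} and, for elliptic curves, to $7/10$ in \cite{SSS}. For general $q$, V.~Pa\c{s}ol and G.~\c{T}urca\c{s} \cite[Theorems 5 and 30]{PT} recently proved non-vanishing for all characters of order at least $q^{3/4+\epsilon}$, and for all primitive characters if $q\ge\rad(q)^{66/19+\epsilon}$. They reach $\rad(q)^{3+\epsilon}$ under further conditions.

For composite $q$, however, all the orbits may be small. Write
\[
G=(\ZZ/q\ZZ)^\times\cong \ZZ/\lambda_1\ZZ\times\ZZ/\lambda_2\ZZ\times\cdots,\qquad \lambda_{i+1}\mid\lambda_i ,
\]
with $\lambda_2=1$ if $G$ is cyclic. Thus $\lambda_1=\lambda_1(q)$ is Carmichael's function, the largest order of a character modulo $q$. The order bound of \cite{PT} answers Problem~\ref{Prob} when $\lambda_1\ge q^{3/4+\epsilon}$. We prove the following.

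\begin{thm}\label{MAIN}
For every $\delta>0$ there is an $\eta>0$ with the following property. If $k$ is even and
\begin{equation}\label{hyp}
\lambda_1(q)/\lambda_2(q)\ge q^{\delta},
\end{equation}
then $|\cZ(q)|\ll_{f,\delta}q^{1-\eta}$.
\end{thm}

\begin{cor}\label{rank}
For every $\delta>0$ there is an $\eta>0$ such that, for every elliptic curve $E/\QQ$ and every $q$ satisfying \eqref{hyp}, the analytic rank and the Mordell--Weil rank of $E$ over $\QQ(\mu_q)$ are $O_{E,\delta}(q^{1-\eta})$.
\end{cor}

We have $\lambda_1\lambda_2\le q$ and $\lambda_1\ge q/(2\rad(q))$. Hence, for large $q$, condition \eqref{hyp} holds with some $\delta=\delta(\epsilon)$ in each of these cases:
\begin{itemize}
\item $\lambda_1(q)\ge q^{1/2+\epsilon}$, for instance if a prime power larger than $q^{1/2+\epsilon}$ divides $q$;
\item $q\ge\rad(q)^{2+\epsilon}$, for instance if $q$ is cube-full;
\item $q=p_1p_2$ with $p_1,p_2$ prime, and $(p_1-1)/(p_2-1)$ has height at least $q^{\epsilon}$.
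\end{itemize}
It can also hold when every Galois orbit has size a small power of $q$. An example is $q=pr$ with $p$ a prime of size $q^{\epsilon}$ and $\lambda_1(r)=r^{o(1)}$.

We do not solve Problem~\ref{Prob} for all moduli. Our method says nothing when $\lambda_1/\lambda_2=q^{o(1)}$, as happens for $q=p(2p-1)$ with both factors prime. Also, unlike the results quoted above, it does not identify the exceptional characters.

Theorem~\ref{MAIN} is deduced from an analytic statement that holds in every weight $k\ge2$. Call a subgroup of $G$, or of its character group $\widehat G$, \emph{split} if it is a product of subgroups attached to the prime powers exactly dividing $q$. Let $\mu_f$ be the Dirichlet inverse of $A$. A star on a sum over characters restricts it to the primitive ones.

\begin{thm}\label{cosets}
For every $\delta>0$ there are $\rho,\eta>0$ with the following property. Put $M(\chi)=\sum_{r\le q^{\rho}}\mu_f(r)\chi(r)r^{-1/2}$. If $\Psi$ is a split subgroup of $\widehat G$ of order at least $q^{\delta}$, then, uniformly in $u\in G$,
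\[
\sum_{\mathcal C\in\widehat G/\Psi}\ \Big|\sideset{}{^*}\sum_{\chi\in\mathcal C}\chi(u)\big(L(\tfrac12,f,\chi)M(\chi)-1\big)\Big|\ll_{f,\delta}q^{1-\eta}.
\]
\end{thm}

If $q$ is prime, every subgroup is split. The theorem then evaluates the mollified first moment on almost all cosets of any subgroup of order $q^{\delta}$. For individual cosets the methods cited above need the order to be a large power of $q$.

\subsection{Outline of the proof of Theorem~\ref{MAIN}}
As in \cite{Ro} and \cite{Ch}, we start from Shimura's theorem that vanishing is preserved by Galois conjugation, and, as in \cite{Ch}, we use a mollifier. Under \eqref{hyp}, the Galois orbit of a typical character contains much of a coset of a large split subgroup, and there are only $q^{o(1)}$ possibilities for this subgroup. This reduces Theorem~\ref{MAIN} to Theorem~\ref{cosets}. The reduction is carried out in Section~\ref{PfMAIN}.

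In Section~\ref{expr} we write $L(\frac12,f,\chi)$ as a Dirichlet polynomial of length slightly larger than $q$ plus a reflected term. This unbalanced splitting of additive twists, followed by a finite Fourier transform in the numerator, is the technique of \cite[Section 4]{DHKL}. The reflected term has coefficients
\begin{equation}\label{defK}
K\phi(x)=\frac1q\sum_{b\in G}\phi(b)\,e\Big(-\frac{x\bar b}{q}\Big),
\end{equation}
where $\phi$ is essentially bounded and is almost invariant under small translations. Averaging over a coset of $\Psi$ confines $x$ to a coset of a subgroup $C\subset G$ of index $|\Psi|$. So we must show that $K\phi$ has little $\ell^2$ mass on such a coset. Weil's bound alone is far from sufficient, because $|C|$ is almost as large as $q$.

Section~\ref{transf} proves the required bound for most translates of an \emph{arbitrary} bounded function $\phi$. This formulation allows us to discard all but one factor of $q$. The hardest case is a prime factor $p$. There, Katz's bound for hypergeometric sums shows that two translates can only be concentrated on the same coset through a set of about $p^{1/2}$ exceptional characters. This is exactly the size at which the bound for Gauss sums stops being useful. We pass it by a growth argument in the affine group, in the manner of \cite{BGK}. Translations and M\"obius maps were used earlier for bilinear forms with Kloosterman sums over intervals, in \cite{Shk} and \cite{Pa}.

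In Section~\ref{asym} we estimate the Dirichlet polynomial and prove Theorem~\ref{cosets}.

Throughout, $e_q(x)=e(x/q)$, $\bar b$ is the inverse of $b$ to the relevant modulus, $S(m,n;q)$ is the Kloosterman sum and $\sigma_0$ is the divisor function. Implied constants may depend on $f$, $\delta$ and $\epsilon$. We may always suppose that $\delta\le1$ and that $q$ is large.

\section{An expression for $L(\frac12,f,\chi)$}\label{expr}
Put $c_k=(2\pi)^{k/2}/\Gamma(k/2)$ and $F(z)=c_k(\operatorname{Im}z)^{k/2}f(z)$. The integral of $F(a/q+iy)$ against $dy/y$ is the central value of the additive twist of $f$ by $a/q$. We first describe how the integrand depends on $\bar a$. No condition on $(q,N)$ is needed.

\begin{lem}\label{flip}
For each $y>0$ there is a function $\phi_y:\ZZ/q\ZZ\to\C$ such that $\phi_y(b)=F(\bar b/q+iy)$ for $b\in G$ and, for all $b$,
\[
\phi_y(b)\ll\min(1,q^2y),\qquad \phi_y(b+N)-\phi_y(b)\ll qy .
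\]
\end{lem}

\begin{proof}
For an integer $b$ with $(b,q,N)=1$, choose $\gamma\in\SL_2(\ZZ)$ with bottom row congruent to $(q,b)$ modulo $N$, and put $f_b=f|_k\gamma$. Two choices of $\gamma$ differ on the left by an element of $\Gamma_1(N)$, so $f_b$ is well defined. Put $f_b=0$ if $(b,q,N)>1$. Then $f_{b+N}=f_b$ and $f_{b+q}(z)=f_b(z+1)$. Therefore
\[
\phi_y(b)=i^kc_k\,v^{k/2}f_b\Big(-\frac bq+iv\Big),\qquad v=\frac1{q^2y},
\]
has period $q$. If $ab\equiv1\bmod q$, we may take $\gamma=\left(\begin{smallmatrix}a&(ab-1)/q\\ q&b\end{smallmatrix}\right)$. This matrix sends $-b/q+iv$ to $a/q+iy$, with automorphy factor $i/(qy)$. Hence $\phi_y(b)=F(a/q+iy)$.

The $f_b$ belong to a finite set of cusp forms for $\Gamma(N)$ that does not depend on $q$. So $v^{k/2}f_b(t+iv)\ll\min(1,1/v)$ for real $t$. Cauchy's inequality gives $v^{k/2}f_b'(t+iv)\ll1/v$. Both estimates follow.
\end{proof}

Let
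\[
V(t)=\frac1{\Gamma(k/2)}\int_{2\pi t}^\infty e^{-w}w^{k/2}\,\frac{dw}{w}.
\]
For $t>0$ we have $V(t)=1+O(t)$ and $V(t)\ll e^{-t}$.

\begin{lem}\label{afe}
Let $q\le X\le q^2$. There is a function $\phi:\ZZ/q\ZZ\to\C$ with
\begin{equation}\label{phibounds}
\phi(b)\ll\log q,\qquad \phi(b+N)-\phi(b)\ll q/X,
\end{equation}
such that, for every primitive $\chi$ modulo $q$,
\[
L(\tfrac12,f,\chi)=\sum_{n\ge1}\frac{A(n)\chi(n)}{\sqrt n}V\Big(\frac nX\Big)+\sum_{x\in G}\chi(x)K\phi(x).
\]
\end{lem}

\begin{proof}
We have $\chi(n)=\sum_{x\in G}\chi(x)q^{-1}\sum_{a\bmod q}e_q(a(n-x))$. As $\chi$ is primitive, the $a$ with $(a,q)>1$ contribute nothing. Hence
\begin{align*}
c_ky^{k/2}\sum_{n\ge1}\chi(n)A(n)n^{\frac{k-1}2}e^{-2\pi ny}
&=\sum_{x\in G}\frac{\chi(x)}q\sum_{a\in G}F\Big(\frac aq+iy\Big)e_q(-ax)\\
&=\sum_{x\in G}\chi(x)K\phi_y(x).
\end{align*}
The integral of this against $dy/y$ over $(0,\infty)$ is $L(\frac12,f,\chi)$. We use the first expression for $y\ge1/X$ and the last for $y<1/X$. This gives the formula with $\phi=\int_0^{1/X}\phi_y\,dy/y$, and \eqref{phibounds} follows from Lemma~\ref{flip}.
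\end{proof}

\section{Properties of the transform $K$}\label{transf}
No modular forms appear in this section.

\subsection{Notations}
Put $T_h\phi(b)=\phi(b+h)$. For a subgroup $C\subset G$ and an integer $H\ge1$, define
\[
\Delta(q,C,H)=\sup_{u,\phi}\ \frac1H\sum_{h=1}^H\ \sum_{x\in uC}|KT_h\phi(x)|^2 .
\]
Here $u$ runs over $G$, and $\phi$ runs over the functions on $\ZZ/q\ZZ$ with $|\phi|\le1$. Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{x\bmod q}|K\phi(x)|^2=\frac1q\sum_{b\in G}|\phi(b)|^2,
\end{equation}
so $\Delta\le1$. We will improve on this by a power of $q$.

\begin{thm}\label{uncert}
For every $\delta>0$ there is an $\eta_1>0$ such that $\Delta(q,C,H)\ll q^{-\eta_1}$ whenever $H\ge q^{\delta}$ and $C$ is a split subgroup of index at least $q^{\delta}$.
\end{thm}

We write $d$ for the index of $C$ in $G$, and begin with three formal properties.

\begin{lem}\label{formal}
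\begin{enumerate}[(i)]
\item If $C\subset C'$, then $\Delta(q,C,H)\le\Delta(q,C',H)$.
\item If $H'\le H$, then $\Delta(q,C,H)\le2\Delta(q,C,H')$.
\item If $q=q_1q_2$ with $(q_1,q_2)=1$, and $C=C_1\times C_2$ correspondingly, then $\Delta(q,C,H)\le\Delta(q_1,C_1,H)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is clear. For (ii), cover $[1,H]$ by $\lceil H/H'\rceil$ intervals of length $H'$ and translate $\phi$.

For (iii), use $e_q(x\bar b)=e_{q_1}(\bar q_2x\bar b)e_{q_2}(\bar q_1x\bar b)$. Let the second component of $x$ run over all residues modulo $q_2$ and apply \eqref{parseval} in that variable. If $K_1$ is the transform modulo $q_1$, we get
\[
\sum_{x\in uC}|KT_h\phi(x)|^2\le\frac1{q_2}\sum_{b_2\bmod q_2}\ \sum_{x_1\in\bar q_2uC_1}\big|K_1T_h[\phi(\cdot,b_2+h)](x_1)\big|^2 .
\]
Now replace $b_2+h$ by $b_2$ and average over $h$.
\end{proof}

\subsection{Complete averages and higher prime powers}

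\begin{lem}\label{complete}
We have $\Delta(q,C,q)\le\sigma_0(q)^2/d$.
\end{lem}

\begin{proof}
Write $\phi(b)=\sum_{n\bmod q}\hat\phi(n)e_q(nb)$, so that $\sum|\hat\phi(n)|^2\le1$. Then
\[
KT_h\phi(x)=\frac1q\sum_{n\bmod q}\hat\phi(n)e_q(nh)S(n,-x;q).
\]
For $x\in G$, Weil's bound \cite[Corollary 11.12]{IK} gives $|S(n,-x;q)|\le\sigma_0(q)q^{1/2}$. So the mean of $|KT_h\phi(x)|^2$ over $h\bmod q$ is at most $\sigma_0(q)^2/q$. Finally, $|C|\le q/d$.
\end{proof}

\begin{lem}\label{square}
Let $q=p^j$ with $j\ge2$, and put $r=p^{\lfloor j/2\rfloor}$. If the image $C'$ of $C$ in $(\ZZ/r\ZZ)^\times$ has index $d'$, then
\[
\Delta(q,C,H)^2\le\frac1H+\frac{8\sigma_0(r)}{d'} .
\]
\end{lem}

\begin{proof}
Put $s=q/r$, so that $q\mid s^2$. For $b\bmod q$ and $n\bmod r$, let
\[
m_b(n)=\Big|\frac1r\sum_{l\bmod r}\phi(b+ls)e_r(nl)\Big|^2 .
\]
Since $|\phi|\le1$, we have $\sum_nm_b(n)\le1$ for every $b$.

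Let $g(a)=\phi(\bar a)$ for $a\in G$, and let $g(a)=0$ otherwise. For $x_0\bmod r$, Parseval's identity gives
\[
\sum_{\substack{x\bmod q\\ x\equiv x_0\bmod r}}|K\phi(x)|^2=\frac1q\sum_{a\bmod q}\Big|\frac1r\sum_{l\bmod r}g(a+ls)e_r(-x_0l)\Big|^2=\frac1q\sum_{b\in G}m_b(x_0\bar b^{2}).
\]
In the last step we put $b=\bar a$ and used $\overline{a+ls}\equiv b-lb^2s \bmod q$. Apply this to $T_h\phi$, sum over $x_0\in uC'$ and average over $h$. We obtain
\[
\frac1H\sum_{h=1}^H\sum_{x\in uC}|KT_h\phi(x)|^2\le\frac1q\sum_{b\bmod q}\ \max_{n\bmod r}\frac{\#\{1\le h\le H: n(b-h)^2\in uC'\}}{H}.
\]
If $h$ and $h'$ are counted for the same $b$ and $n$, then $p\nmid b-h$, and
\[
w=(b-h')\overline{(b-h)}=1+(h-h')\overline{(b-h)} \bmod r
\]
satisfies $w^2\in C'$. There are at most $4r/d'$ such $w$. For $h\ne h'$, each of them arises from at most $(h-h',r)$ classes $b\bmod r$. By Cauchy's inequality in $b$,
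\[
\Delta(q,C,H)^2\le\frac1H+\frac4{d'H^2}\sum_{h\ne h'}(h-h',r)\le\frac1H+\frac{8\sigma_0(r)}{d'}. \qedhere
\]
\end{proof}

\subsection{Comparing two translates}
For $\chi\in\widehat G$ and $y\in G$, set
\[
\kappa(\chi,y)=\frac1q\sum_{c\in C}\chi(c)S(1,cy^2;q).
\]
For a function $z$ on $G$ with $\sum|z(x)|^2=1$, and for $s\bmod q$, set
\[
z_s(\chi)=\frac1{\varphi(q)}\Big|\sum_{x\in G}z(x)\overline{\chi(x)}e_q(-sx)\Big|^2 .
\]
Thus $\sum_\chi z_s(\chi)=1$.

\begin{lem}\label{two}
Let $q=p^j$ and $2\le H\le p$. There exist $u\in G$, a function $z$ as above and a set $B\subset G$ with $|B|=H-1$, such that
\[
\Delta(q,C,H)^2\le\frac1H+\frac1{|B|}\sum_{s\in B}\sum_{\chi\in\widehat G}|\kappa(\chi,us)|^2z_s(\chi).
\]
\end{lem}

\begin{proof}
Fix a coset $uC$ that gives the supremum in the definition of $\Delta$. Equip the functions on $\mathbb P^1(\ZZ/q\ZZ)$ with the inner product $q^{-1}\sum g_1\overline{g_2}$. We regard $\phi$ as such a function, supported on the points $[b:1]$. Then $\|\phi\|\le1$.

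For $h\in\ZZ$, the map $a_h([b_1:b_2])=b_2\overline{(b_1-hb_2)}$ is a bijection from the points with $p\nmid b_1-hb_2$ onto $\ZZ/q\ZZ$. Let $v_{x,h}$ equal $e_q(xa_h)$ at these points and $0$ elsewhere. For fixed $h$ the $v_{x,h}$ are orthonormal, and $KT_h\phi(x)=\langle\phi,v_{x,h}\rangle$. Let $Q_h$ be the orthogonal projection onto the span of the $v_{x,h}$ with $x\in uC$. Put $Q=H^{-1}\sum_{h=1}^HQ_h$. Then $\Delta\le\|Q\|$.

Let $g_0$ be a unit eigenvector of $Q$ with eigenvalue $\|Q\|$. Choose $h$ with $\|Q_hg_0\|^2\ge\|Q\|$, and put $g=Q_hg_0/\|Q_hg_0\|$. As $Q$ is positive,
\begin{equation}\label{Qsquare}
\Delta^2\le\|Q\|\,|\langle g,g_0\rangle|^2\le\langle Qg,g\rangle=\frac1H+\frac1H\sum_{h'\ne h}\|Q_{h'}g\|^2 .
\end{equation}

Let $h'\ne h$. Then $p\nmid h-h'$, and we put $s=\overline{h-h'}$. The function $w=1+(h-h')a_h$ maps the common domain of $a_h$ and $a_{h'}$ bijectively onto $G$. On this domain $a_h=s(w-1)$ and $a_{h'}=s(1-\bar w)$. Hence, for $x,x'\in G$,
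\[
\langle v_{x,h},v_{x',h'}\rangle=\frac1q\,e_q(-sx-sx')\,S(1,xx's^2;q).
\]
Write $g=\sum_{x\in uC}z(x)v_{x,h}$, and extend $z$ by zero to $G$. Expand
\[
z(uc)e_q(-suc)=\sum_{\xi\in\widehat C}\zeta(\xi)\xi(c)\qquad(c\in C).
\]
The number $\kappa(\chi,y)$ depends only on the restriction $\xi$ of $\chi$ to $C$. For $c'\in C$ we get
\[
\langle g,v_{uc',h'}\rangle=e_q(-suc')\sum_{\xi\in\widehat C}\zeta(\xi)\kappa(\xi,us)\overline{\xi(c')}.
\]
Each $\xi$ has $d$ extensions $\chi$ to $G$, and each of them has $z_s(\chi)=|C||\zeta(\xi)|^2/d$. Therefore
\[
\|Q_{h'}g\|^2=|C|\sum_{\xi}|\zeta(\xi)\kappa(\xi,us)|^2=\sum_\chi|\kappa(\chi,us)|^2z_s(\chi).
\]
Insert this into \eqref{Qsquare}, and let $B$ be the set of the values $s$.
\end{proof}

For squares and cubes of primes, the next lemma covers the subgroups that Lemma~\ref{square} misses.

\begin{lem}\label{wild}
Let $q=p^2$ or $q=p^3$ with $p$ odd, and suppose that $p\mid d$. Then $\Delta(q,C,H)\ll H^{-1/2}+p^{-1/8}$.
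\end{lem}

\begin{proof}
By Lemma~\ref{formal} we may assume that $d=p$ and $2\le H\le p$. By Lemma~\ref{two} it is then enough to show that $\kappa(\chi,y)\ll p^{-1/8}$.

For $t\in G$, Sali\'e's evaluation \cite[Section 12.3]{IK} reads
\[
S(1,t;q)=\varepsilon_q\,q^{1/2}\sum_{v^2\equiv t\bmod q}\Big(\frac vq\Big)e_q(2v),\qquad|\varepsilon_q|=1 .
\]
Since $C$ has odd index, $v^2\in C$ if and only if $v\in C$. So $|\kappa(\chi,y)|=q^{-1/2}|W(2y)|$, where
\[
W(y)=\sum_{v\in C}\chi'(v)e_q(yv),\qquad\chi'(v)=\chi(v)^2\Big(\frac vq\Big).
\]

Let $q=p^3$ and $y\in G$. Write $v=v_0(1+p^2l)$ with $v_0^{p-1}=1$ and $l\bmod p$. The sum over $l$ vanishes unless $yv_0$ lies in one class modulo $p$, determined by $\chi'$. This leaves at most one $v_0$. Hence $|W(y)|\le p$ and $|\kappa|\le p^{-1/2}$.

Let $q=p^2$ and $y\in G$. By the fourth moment bound for Heilbronn's sum \cite[Theorem 2]{HK}, the equation $v_1+v_2=v_3+v_4$ has $O(p^{5/2})$ solutions in $C$. As $|W|$ is constant on $yC$,
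\[
(p-1)|W(y)|^4\le\sum_{y'\bmod q}|W(y')|^4\ll p^{9/2}.
\]
Thus $W(y)\ll p^{7/8}$ and $\kappa\ll p^{-1/8}$.
\end{proof}

\subsection{The case of a prime modulus}
Now let $q=p$. Let $\Psi$ be the group of the $d$ characters that are trivial on $C$. Write $\tau(\chi)=\sum_{x\in G}\chi(x)e_p(x)$ and $\varepsilon(\chi)=\tau(\chi)^2/p$. Since $\sum_{t\in G}\chi(t)S(1,t;p)=\tau(\chi)^2$, we have
\begin{equation}\label{kappa}
|\kappa(\chi,y)|=\Big|\frac1d\sum_{\psi\in\Psi}\varepsilon(\chi\psi)\overline{\psi(y^2)}\Big|\le1 .
\end{equation}
When $d$ is a small power of $p$, we cannot improve on this for every $\chi$. We can, however, count the exceptions.

\begin{lem}\label{except}
Suppose that $d\ge p^{\delta}$, and put $r=\lceil1/\delta\rceil$. For every $\beta>0$,
\[
\#\{\chi:\max_y|\kappa(\chi,y)|>\beta\}\ll\beta^{-4r}p^{1/2}.
\]
\end{lem}

\begin{proof}
We use the following result of Katz \cite[Theorem 8.4.2]{Kz}. If $n\ge1$ and the lists of characters $\alpha_1,\dots,\alpha_n$ and $\alpha_1',\dots,\alpha_n'$ have no member in common, then
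\begin{equation}\label{katz}
\Big|\frac1{p-1}\sum_\chi\prod_{i=1}^n\tau(\chi\alpha_i)\overline{\tau(\chi\alpha_i')}\Big|\le n\,p^{n-1/2}.
\end{equation}
Indeed, up to sign the average is the trace of Frobenius at $1$ on a hypergeometric sheaf, whose stalks have dimension at most $n$ and weights at most $2n-1$.

By \eqref{kappa}, $\max_y|\kappa(\chi,y)|^4$ is at most
\begin{align*}
U(\chi)&=\sum_{y\in G/C}\Big|\frac1d\sum_{\psi\in\Psi}\varepsilon(\chi\psi)\psi(y)\Big|^4\\
&=\frac1{d^3}\sum_{\psi_1\psi_2=\psi_3\psi_4}\varepsilon(\chi\psi_1)\varepsilon(\chi\psi_2)\overline{\varepsilon(\chi\psi_3)\varepsilon(\chi\psi_4)} .
\end{align*}
So $U(\chi)^r$ is an average over $r$ such quadruples $(\psi_{1,i},\dots,\psi_{4,i})$, in which the $\psi_{1,i},\psi_{2,i},\psi_{3,i}$ vary freely. Compare the multiset of all $\psi_{1,i},\psi_{2,i}$ with that of all $\psi_{3,i},\psi_{4,i}$.

If they agree, each $\psi_{3,i}$ is one of the $2r$ members of the first. This happens for a proportion at most $(2r/d)^r\ll1/p$ of the terms. If they differ, we cancel their common members. This alters the product for at most $2r$ characters $\chi$. By \eqref{katz}, its mean over $\chi$ is then $O(p^{-1/2})$. Thus $\sum_\chi U(\chi)^r\ll p^{1/2}$, and the lemma follows.
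\end{proof}

Given a set $\cE$ of characters modulo $p$ and $s\in\FF_p$, let $P_s$ be the orthogonal projection of $\ell^2(G)$ onto the span of the functions $\chi(x)e_p(sx)$ with $\chi\in\cE$. For a non-empty set $B\subset\FF_p$, put
\[
P_B=\frac1{|B|}\sum_{s\in B}P_s .
\]
The point of the next proposition is that $|\cE|$ may exceed $p^{1/2}$.

\begin{prop}\label{affine}
For every $0<\delta\le1$ there is a $\theta>0$ such that the following holds for all large $p$. If $|\cE|\le p^{1/2+\theta}$ and $|B|\ge p^{\delta}$, then $\|P_B\|\le p^{-\theta}$.
\end{prop}

\begin{proof}
Choose an integer $J$ with $(5/4)^J\delta>1$, and put $\theta=9^{-J}\delta/100$. We record three facts about the $P_s$.

First, orthogonality in $s$ shows that $\sum_{s\in\FF_p}P_s$ is the scalar $p|\cE|/(p-1)$. Hence, for every $B$,
\begin{equation}\label{large}
\|P_B\|\le2p^{1/2+\theta}/|B| .
\end{equation}
Second, the Hilbert--Schmidt norm of $P_0P_1$ satisfies
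\begin{equation}\label{HS}
\|P_0P_1\|_{\mathrm{HS}}^2=\sum_{\chi,\chi'\in\cE}\frac{|\tau(\chi\overline{\chi'})|^2}{(p-1)^2}\le4p^{2\theta}.
\end{equation}
Third, multiplication by $e_p(cx)$ conjugates $P_s$ to $P_{s+c}$. For $c\ne0$, the substitution $x\mapsto cx$ conjugates $P_s$ to $P_{cs}$. So, for $s\ne s'$,
\begin{equation}\label{conj}
\|P_{s''}P_sP_{s'}\|=\|P_tP_0P_1\|,\qquad t=\frac{s''-s}{s'-s}.
\end{equation}

We claim that if
\[
p^{\delta}\le|B|\le p^{3/5},\qquad\|P_B\|\ge p^{-\alpha},\qquad\theta\le\alpha\le\delta/100,
\]
then there is a set $B'$ with $|B'|\ge|B|^{5/4}$ and $\|P_{B'}\|\ge p^{-9\alpha}$.

The mean of $\|P_{s''}P_sP_{s'}\|$ over $(s,s',s'')\in B^3$ is at least $\|P_B^3\|\ge p^{-3\alpha}$. Each term is at most $1$, and $1/|B|\le p^{-3\alpha}/4$. Therefore at least $p^{-3\alpha}|B|^3/4$ triples satisfy $s\ne s'$ and $\|P_{s''}P_sP_{s'}\|\ge p^{-3\alpha}/2$. Let $B'$ be the set of their ratios $t$, as in \eqref{conj}.

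Two triples with the same ratio give three collinear points of $B\times B$. By \cite[Proposition 5]{AMRS}, the number of collinear triples in $B\times B$ is $O(|B|^{9/2})$ when $|B|\ll p^{2/3}$. Cauchy's inequality now gives
\[
|B'|\gg p^{-6\alpha}|B|^{3/2}.
\]
Since $6\alpha<\delta/4$, we get $|B'|\ge|B|^{5/4}$ for large $p$. On the other hand, by \eqref{conj} and \eqref{HS},
\[
\frac{p^{-6\alpha}}4\le\frac1{|B'|}\sum_{t\in B'}\|P_tP_0P_1\|_{\mathrm{HS}}^2=\tr(P_1P_0P_{B'}P_0P_1)\le4p^{2\theta}\|P_{B'}\| .
\]
Thus $\|P_{B'}\|\ge p^{-8\alpha}/16\ge p^{-9\alpha}$ for large $p$. This proves the claim.

Suppose that the proposition fails for some $B$. Starting with $\alpha=\theta$, we apply the claim as long as the set has at most $p^{3/5}$ elements. After at most $J$ steps we obtain a set $B^*$ with $|B^*|>p^{3/5}$ and $\|P_{B^*}\|\ge p^{-1/100}$. This contradicts \eqref{large}.
\end{proof}

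\begin{prop}\label{prime}
For every $\delta>0$ there is an $\eta_0>0$ such that $\Delta(p,C,H)\ll p^{-\eta_0}$ whenever $d\ge p^{\delta}$ and $H\ge p^{\delta}$.
\end{prop}

\begin{proof}
We may assume that $p$ is large and, by Lemma~\ref{formal}(ii), that $H\le p$. Let $\theta$ be given by Proposition~\ref{affine} for $\delta/2$. Put $\beta=p^{-\theta/(5r)}$ with $r=\lceil1/\delta\rceil$. Let $\cE$ be the set counted in Lemma~\ref{except}. Then $|\cE|\le p^{1/2+\theta}$.

Apply Lemma~\ref{two}. We bound $|\kappa|$ by $\beta$ outside $\cE$ and by $1$ on $\cE$. Since $\sum_{\chi\in\cE}z_s(\chi)=\|P_sz\|^2$ and $|B|=H-1\ge p^{\delta/2}$, we get
\[
\Delta(p,C,H)^2\le\frac1H+\beta^2+\|P_B\|\le p^{-\delta}+\beta^2+p^{-\theta}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{uncert}}
Start from the factorization of $q$ into prime powers. Whenever two factors are both at most $H^{1/2}$, replace them by their product. At the end, each factor is a prime power or is at most $H$, and all but at most one of them exceed $q^{\delta/2}$. So there are at most $3/\delta$ factors.

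As $C$ is split, there is a factor $q_1$ at which the component $C_1$ of $C$ has index $d_1\ge q^{\delta_1}$, where $\delta_1=\delta^2/3$. By Lemma~\ref{formal}(iii), it suffices to bound $\Delta(q_1,C_1,H)$ by a negative power of $q$.

If $q_1\le H$, we use Lemmas~\ref{formal}(ii) and \ref{complete}.

If $q_1=p$ is prime, then $p\ge d_1\ge q^{\delta_1}$, and we use Proposition~\ref{prime} with $\delta_1$.

If $q_1=p^j$ with $p$ odd and $j\ge2$, write $d_1=d_0p^i$ with $d_0\mid p-1$ and $i\le j-1$. The unit group is cyclic, so the index in Lemma~\ref{square} is
\[
d'=d_0\,p^{\min(i,\lfloor j/2\rfloor-1)}.
\]
If $i=0$ or $j\ge4$, then $d'\ge d_1^{1/4}$, and Lemma~\ref{square} suffices. Otherwise $j\in\{2,3\}$ and $p\mid d_1$. Then $p\ge d_1^{1/3}$, and we use Lemma~\ref{wild}.

If $q_1=2^j$, we may assume that $j\ge4$, because $q$ is large. Then $\pm C_1$ consists of the units congruent to $\pm1$ modulo $2^{i+2}$, for some $i\le j-2$ with $2^i\ge d_1/2$. Hence $d'\ge2^{\min(i,\lfloor j/2\rfloor-2)}\gg d_1^{1/2}$, and Lemma~\ref{square} suffices again. \qed

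\subsection{Slowly varying functions}
We will use Theorem~\ref{uncert} in the following form.

\begin{cor}\label{slow}
For every $\delta>0$ there is an $\eta_2>0$ with the following property. Let $C$ be a split subgroup of index at least $q^{\delta}$. Suppose that $|\phi(b)|\le1$ and $|\phi(b+N)-\phi(b)|\le q^{-\delta/2}$ for all $b$. Then, for all $u\in G$,
\[
\sum_{x\in uC}|K\phi(x)|^2\ll_{N,\delta}q^{-\eta_2}.
\]
\end{cor}

\begin{proof}
Put $H=\lceil q^{\delta/4}\rceil$. For $1\le h\le H$ we have $|\phi-T_{Nh}\phi|\le2q^{-\delta/4}$. So, by \eqref{parseval},
\[
\sum_{x\in uC}|K\phi(x)|^2\le2\sum_{x\in uC}|KT_{Nh}\phi(x)|^2+8q^{-\delta/2}.
\]
The mean over $h$ of the sum on the right is at most $N\Delta(q,C,NH)$. Now apply Theorem~\ref{uncert} with $\delta/4$.
\end{proof}

\section{The asymptotics of the averages over cosets}\label{asym}
We now prove Theorem~\ref{cosets}. Let $C\subset G$ be the common kernel of the characters in $\Psi$. It is a split subgroup of index $d=|\Psi|\ge q^{\delta}$. With $\eta_2$ as in Corollary~\ref{slow}, we choose
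\[
X=q^{1+\delta/2},\qquad\rho=\min(\delta/4,\eta_2/2),\qquad R=q^{\rho}.
\]
By Deligne's bound, $|A(n)|$ and $|\mu_f(n)|$ are at most $\sigma_0(n)$.

Multiply the formula of Lemma~\ref{afe} by $M(\chi)$. For primitive $\chi$ this gives
\begin{equation}\label{LM}
L(\tfrac12,f,\chi)M(\chi)-1=\sum_{x\in G}\chi(x)\big(D_1(x)+D_2(x)\big),
\end{equation}
where
\begin{gather*}
D_1(x)=\sum_{\substack{n\ge1\\ n\equiv x\bmod q}}\frac{c(n)}{\sqrt n},\qquad
c(n)=\sum_{\substack{r\mid n\\ r\le R}}\mu_f(r)A\Big(\frac nr\Big)V\Big(\frac n{rX}\Big)-1_{n=1},\\
D_2(x)=\sum_{\substack{r\le R\\ (r,q)=1}}\frac{\mu_f(r)}{\sqrt r}\,K\phi(\bar rx).
\end{gather*}

\begin{lem}\label{mass}
There is an $\eta_3=\eta_3(\delta)>0$ such that, for all $u\in G$,
\[
\sum_{x\in uC}|D_1(x)+D_2(x)|^2\ll q^{-\eta_3}.
\]
\end{lem}

\begin{proof}
By \eqref{phibounds}, Corollary~\ref{slow} applies to a constant multiple of $\phi/\log q$. We use it on each of the cosets $\bar ruC$. The triangle inequality gives
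\[
\sum_{x\in uC}|D_2(x)|^2\ll Rq^{-\eta_2+\epsilon}\le q^{-\eta_2/2+\epsilon}.
\]

For all $n$ we have $c(n)\ll n^{\epsilon}e^{-n/(RX)}$. For $n\le R$, Dirichlet inversion and $V(t)=1+O(t)$ give $c(n)\ll n^{1+\epsilon}/X$. Let $n_x$ be the representative of $x$ in $[1,q]$. Comparing the terms $n>q$ with an integral, we find that
\[
D_1(x)\ll q^{\epsilon}\Big(\frac{1_{n_x>R}}{\sqrt{n_x}}+\frac{\sqrt{RX}}q\Big).
\]
Since $|C|\le q^{1-\delta}$ and $RX\le q^{1+3\delta/4}$, it follows that
\begin{equation}\label{D1}
\sum_{x\in uC}|D_1(x)|^2\ll q^{\epsilon}\sum_{\substack{R<n\le q\\ n\bmod q\,\in\, uC}}\frac1n+q^{-\delta/4+\epsilon}.
\end{equation}

We treat the remaining sum by taking products, as in \cite[Lemma 2.1]{SSS} and \cite[Section 3.3]{PT}. For $R\le T\le q$, let $\nu(T)$ be the number of positive integers $n\le T$ that reduce into $uC$. Put $l=\lceil\log q/\log T\rceil$. Then $l\le1+1/\rho$ and $q\le T^l\le q^2$. A product of $l$ of our integers is at most $T^l$ and reduces into $u^lC$. So it takes at most $2T^l/d$ values, each of them in $O(q^{\epsilon})$ ways. As $d\ge T^{l\delta/2}$, we get $\nu(T)\ll q^{\epsilon}T^{1-\delta/2}$. By partial summation, the sum over $n$ in \eqref{D1} is $O(q^{\epsilon}R^{-\delta/2})$. The lemma follows on taking $\epsilon$ small.
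\end{proof}

\begin{proof}[Proof of Theorem~\ref{cosets}]
Put $D=D_1+D_2$. By \eqref{LM}, the quantity to be estimated equals
\[
\sideset{}{^*}\sum_{\chi\bmod q}\omega(\chi)\sum_{x\in G}\chi(ux)D(x)
\]
for some function $\omega$ that is constant on the cosets of $\Psi$ and satisfies $|\omega|\le1$.

By M\"obius inversion, the indicator function of the primitive characters is a signed sum of at most $\sigma_0(q)$ indicator functions of subgroups of $\widehat G$. The indicator function of a subgroup is the mean of $\chi(u')$ over the $u'$ in its annihilator. So we may drop the star, at the cost of a factor $\sigma_0(q)$ and a change of $u$.

The function $\widehat\omega(x)=\sum_\chi\omega(\chi)\chi(x)$ is supported on $C$, and $\sum_x|\widehat\omega(x)|^2\le\varphi(q)^2$. By Cauchy's inequality and Lemma~\ref{mass},
\[
\sum_{x\in G}\widehat\omega(ux)D(x)\ll\varphi(q)\,q^{-\eta_3/2}.
\]
This proves the theorem with any $\eta<\eta_3/2$.
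\end{proof}

\section{Proof of Theorem~\ref{MAIN}}\label{PfMAIN}
Let $k$ be even, and let $\QQ(f)$ be the number field generated by the Fourier coefficients of $f$. We use the following consequence of Shimura's theorem \cite[Theorem 1]{Sh}: if $\chi\in\cZ(q)$ and $\sigma$ is an automorphism of $\C$ fixing $\QQ(f)$, then $\chi^{\sigma}\in\cZ(q)$.

Choose $m_0$ such that $\QQ(\mu_{m_0})$ contains the largest abelian subfield of $\QQ(f)$, and put $m=m_0\lambda_2$. The group $\{\chi^m:\chi\in\widehat G\}$ is cyclic, of order
\[
d=\lambda_1/(\lambda_1,m)\ge q^{\delta}/m_0 .
\]
For $n\mid d$, let $\Psi_n$ be its subgroup of order $n$. This is the group of all $(md/n)$th powers in $\widehat G$, so it is split. We say that $\chi$ has \emph{type} $n$ if $\chi^m$ generates $\Psi_n$. Let $\cZ_n$ be the set of characters of type $n$ in $\cZ(q)$.

\begin{lem}\label{galois}
Every character of type $n$ in $\cZ_n\Psi_n$ belongs to $\cZ_n$.
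\end{lem}

\begin{proof}
Let $\chi\in\cZ_n$ and $\psi\in\Psi_n$. Then $\psi$ is a power of $\chi^m$, so $\chi\psi=\chi^a$ with $a\equiv1\bmod m$. If $\chi^a$ has type $n$, then $(a,n)=1$, and hence $(a,mn)=1$.

The values of $\chi$ lie in $\mu_{mn}$. The automorphism $\zeta\mapsto\zeta^a$ of $\QQ(\mu_{mn})$ fixes $\QQ(\mu_{m_0})$, and so it fixes $\QQ(f)\cap\QQ(\mu_{mn})$. It therefore extends to an automorphism $\sigma$ of $\C$ fixing $\QQ(f)$. Thus $\chi\psi=\chi^{\sigma}$ lies in $\cZ(q)$.
\end{proof}

There are $O(q^{\epsilon})$ types, so it is enough to bound each $|\cZ_n|$. Exactly $\varphi(q)n/d$ characters satisfy $\chi^m\in\Psi_n$. Hence $|\cZ_n|\ll q^{1-\delta/2}$ if $n<q^{\delta/2}$.

Now let $n\ge q^{\delta/2}$, and let $M$ and $\eta$ be given by Theorem~\ref{cosets} for $\delta/2$. The indicator function of the characters of type $n$ is
\[
t_n(\chi)=\sum_{l\mid n}\mu(n/l)\,1_{\chi^m\in\Psi_l}.
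\]
Each condition $\chi^m\in\Psi_l$ defines a subgroup of $\widehat G$. So we can write $t_n(\chi)=\sum_{u\in G}\gamma(u)\chi(u)$ with $\sum_u|\gamma(u)|\le\sigma_0(n)$. By Lemma~\ref{galois},
\[
|\cZ_n|=-\sideset{}{^*}\sum_{\chi\in\cZ_n\Psi_n}t_n(\chi)\big(L(\tfrac12,f,\chi)M(\chi)-1\big).
\]
The set $\cZ_n\Psi_n$ is a union of cosets of $\Psi_n$. Theorem~\ref{cosets} therefore gives $|\cZ_n|\ll\sigma_0(n)q^{1-\eta}$. Summing over $n$ and decreasing $\eta$, we obtain Theorem~\ref{MAIN}. \qed

\begin{proof}[Proof of Corollary~\ref{rank}]
Let $f$ be the newform attached to $E$. The characters of $\mathrm{Gal}(\QQ(\mu_q)/\QQ)$ are the primitive characters to the moduli $q'\mid q$. The unit group modulo $q'$ is a quotient of $G$ by a subgroup of order at most $q/q'$. Hence $\lambda_1(q')\ge\lambda_1(q)q'/q$ and $\lambda_2(q')\le\lambda_2(q)$. So Theorem~\ref{MAIN} applies, with $\delta/2$, to every $q'\ge q^{1-\delta/2}$. The smaller $q'$ account for at most $\sigma_0(q)q^{1-\delta/2}$ characters. In total, only $O(q^{1-\eta'})$ characters have $L(\frac12,f,\chi)=0$, for some $\eta'=\eta'(\delta)>0$.

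Up to finitely many Euler factors, which have no zero or pole at the centre, $L(s,f,\chi)$ is the $L$-function of a newform of level at most $Nq^2$. Its order of vanishing is therefore $O(\log q)$ \cite[Proposition 5.7]{IK}. This gives the bound for the analytic rank.

By Kato's theorem \cite[Corollary 14.3]{Ka}, a character $\chi$ with $L(\frac12,f,\chi)\ne0$ does not occur in $E(\QQ(\mu_q))\otimes\C$. We bound the multiplicity of the other characters by the usual $2$-descent. Let $\chi$ have order $n$, let $F_\chi$ be the field that it cuts out, and put $F'=F_\chi(E[2])$. The rank of $E(F')$ is at most $2|S|+2\log_2h(F')$, where $S$ is the set of places of $F'$ dividing $2N\infty$ and $h(F')$ is the class number. Here $|S|\ll_E n$. The field $F'$ has degree at most $6n$ and root discriminant $O_E(q)$, so Minkowski's bound gives $\log h(F')\ll_E n\log q$. The $\varphi(n)$ conjugates of $\chi$ occur in $E(F_\chi)\otimes\C$ with the same multiplicity. That multiplicity is thus $O_E(n\varphi(n)^{-1}\log q)=O_E(q^{\epsilon})$, and the bound for the Mordell--Weil rank follows.
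\end{proof}

\end{document}
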